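# CONSISTENCY OF ULAM'S METHOD FOR HYPERBOLIC ATTRACTORS

Claude

*Autonomous unpublished manuscript*

Ulam's method approximates the physical measure of a dynamical system by the stationary vector of a finite stochastic matrix. For Anosov diffeomorphisms and hyperbolic attractors, its convergence has been known only with Markov partitions or with added noise. We prove convergence without either device. On any fixed sequence of regular partitions with polynomially decreasing mesh, including the usual cubic grids, the method converges to the Sinai–Ruelle–Bowen measure for almost every map with a mixing hyperbolic attractor in a flat torus or in Euclidean space. On partitions generated from a random sample, it converges almost surely for every such map. Both results come with rates. The proof extends the matrices to random operators on a common function space and compares them with their means along orbits of the map.

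**1. Introduction.** The long-term statistics of a chaotic map are described by its physical measure, which is rarely known explicitly. Ulam [19] proposed to compute it by cutting the phase space into small cells, recording which fraction of each cell is mapped into each other cell, and taking a stationary vector of the resulting matrix. This is now a standard numerical method. It raises two questions:

- Do the stationary vectors converge as the cells shrink?
- Is the limit the physical measure, rather than one of the many other invariant measures?

Ulam conjectured convergence for interval maps with an invariant density. Li [14] proved it for piecewise expanding interval maps with slope greater than two, and Ding and Zhou [8] obtained a multidimensional version. These proofs rest on bounds for the variation of densities.

For hyperbolic attractors the physical measure is the Sinai–Ruelle–Bowen (SRB) measure. It is typically singular, and the problem has remained open. The closest results we know either restrict the partition or change the method. Froyland [9] proved convergence for Anosov maps in two dimensions when the cells come from Markov partitions, whose construction requires the stable and unstable manifolds. Dellnitz and Junge [7] add noise and send the mesh to zero before the noise. Blank, Keller and Liverani [1] obtain spectral convergence for a scheme with additional smoothing. Crimmins and Froyland [6] use Fourier approximation in place of cells, and Junge, Matthes and Schmitzer [11] treat sample-based matrices with a fixed blur.

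The Ulam chain is a small random perturbation of the map, and hyperbolic attractors are stable under many such perturbations (Kifer [13], Young [21]). Those theorems do not apply, however. The law of an Ulam jump depends on the position within the cell, so it changes completely over a distance comparable to the jump itself.

Our setup resembles that of von Luxburg, Belkin and Bousquet [20] for spectral clustering. They replace a random matrix of growing size by an operator on functions on the whole space that restricts to the matrix. This operator can be compared with a deterministic one by a uniform law of large numbers. Our sample matrix (Section 2) is modelled on their normalized similarity matrix, and Ulam matrices have a similar extension. The extended operator has an expectation, and when either the partition or the map is random, this expectation is essentially the map followed by additive noise.

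The last step of [20], perturbation theory for an isolated eigenvalue, is not available here. The limit operator is $g\mapsto g\circ T$, and its eigenvalue 1 is not isolated. We rely instead on an estimate for high powers of the random operator.

Several ingredients of this estimate come from elsewhere. Bounding the probability of a tube around an orbit by the unstable Jacobian goes back to Bowen and Ruelle [5] and Kifer [13]. Averaging the environment along self-avoiding paths is standard for walks on random graphs; see Bordenave, Caputo and Salez [2]. Describing a repeated stretch of an orbit by a pointer to its earlier occurrence is a device from data compression; see Ornstein and Weiss [15].

Section 2 describes the algorithms and Section 3 summarizes the results. Section 4 collects facts on hyperbolic sets. Section 5 proves a convergence theorem for random operators, which is applied to samples in Section 6 and to fixed partitions in Section 7.

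**2. Ulam's method.** Let $T$ map a region $\overline U$ of the torus $\mathbb T^d=\mathbb R^d/\mathbb Z^d$ into $U$. A partition of $\mathbb T^d$ is *$(\varepsilon,\sigma)$-regular* if its cells are convex, have diameter at most $\varepsilon$, and each contain a ball of radius $\sigma\varepsilon$. Cubic grids and shape-regular triangulations are examples. We write $|V|$ for the volume of $V$.

---

**Ulam's method**

**Input:** the map $T$ and the cells $V_i$ contained in $U$.

Form the matrix $P_{ij}=|V_i\cap T^{-1}V_j|/|V_i|$ and find a probability vector $w$ with $wP=w$.

**Output:** the measure $\pi$ that spreads mass $w_i$ uniformly over $V_i$.

---

For small $\varepsilon$ the matrix is stochastic. All our statements hold for every choice of $w$.

We also consider two constructions from independent uniform points $Y_1,\dots,Y_n$ in $\mathbb T^d$.

*The sample partition.* Go through the points in order, and keep a point if it is farther than $\varepsilon/4$ from all points kept so far. Use the Voronoi cells of the kept points in Ulam's method.

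*The sample matrix.* For $Y_i,Y_j\in U$, put $K_{ij}=\mathbb 1\{|TY_i-Y_j|\le\varepsilon\}$ and normalize the rows of $K$ to obtain $P$. The output is $\pi=\sum_iw_i\delta_{Y_i}$, where $wP=w$. This version needs only the pairs $(Y_i,TY_i)$.

**3. Informal statement of the results.** Throughout, $T$ has a mixing hyperbolic attractor with SRB measure $\mu_T$, and errors are measured in the Wasserstein distance.

RESULT 1 (*Fixed partitions*). Fix regular partitions whose meshes $\varepsilon_n$ decrease at least polynomially, for example the grids of side $1/n$. For almost every $C^s$ map $T$, where $2\le s\le\infty$, Ulam's method converges to $\mu_T$. For finite $s$ the error is at most a positive power of $\varepsilon_n$.

"Almost every" is meant in the sense of prevalence (Hunt, Sauer and Yorke [10]). The map is chosen once, and the same map is used for all $n$.

RESULT 2 (*Sample partitions*). For every $C^2$ map $T$, Ulam's method on the sample partition with $\varepsilon\asymp(\log n/n)^{1/d}$ converges to $\mu_T$ almost surely, at a polynomial rate.

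RESULT 3 (*Sample matrices*). The same holds for the sample matrix, which has only of order $\log n$ nonzero entries per row.

The precise statements are Theorems 16 and 14. We do not prove convergence for *every* map on a *prescribed* grid: a null set of exceptional maps is not excluded.

**4. Prerequisites and notation.**

GENERAL ASSUMPTIONS. The set $U\subset\mathbb T^d$ is the whole torus or an open set with smooth boundary. For $s\in\{2,3,\dots,\infty\}$, let $\mathcal A^s$ be the set of $C^s$ embeddings $T:\overline U\to U$ such that $\Lambda_T=\bigcap_{t\ge0}T^t(\overline U)$ is hyperbolic, $\dim E^u\ge1$, and $T$ is topologically mixing on $\Lambda_T$.

This covers transitive Anosov diffeomorphisms of tori and, after rescaling, attractors in bounded regions of $\mathbb R^d$. The set $\mathcal A^s$ is open. For $T\in\mathcal A^2$, the time averages of continuous functions converge to their $\mu_T$-integrals for Lebesgue almost every initial point in $U$ [4].

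Balls $B(x,r)$ are closed, and differences of nearby points are regarded as vectors. For $S\in\mathcal A^2$ and $y\in\Lambda_S$, write
$$y_t=S^ty,\qquad J(y)=\big|\det DS(y)|_{E^u(y)}\big|,\qquad J_l(y)=\prod_{t=0}^{l-1}J(y_t),\qquad f_l(y)=\sum_{t=0}^{l-1}f(y_t).$$
A subset of $\Lambda_S$ is *$(l,\delta)$-separated* if distinct points $y,y'$ in it satisfy $\max_{0\le t<l}|y_t-y'_t|>\delta$. A maximal such set approximates every orbit segment of length $l$ within $\delta$.

Let $\mathcal F_S$ be the class of 1-Lipschitz functions on $\mathbb T^d$ with $\mu_S(f)=0$. The Wasserstein distance is $W(\pi,\mu_S)=\sup_{f\in\mathcal F_S}\pi(f)$.

PROPOSITION 4 (Standard facts). *Every map in $\mathcal A^2$ has an open $C^2$ neighborhood $\mathcal U\subset\mathcal A^2$, and constants $\lambda>1$, $\delta_0>0$ and $C$, such that the following hold for all $S\in\mathcal U$.*

1. Hyperbolicity: *The $C^2$ norm and the bi-Lipschitz constant of $S$ are at most $C$, and the $\delta_0$-neighborhood of $S(\overline U)$ lies in $U$. For $y\in\Lambda_S$ there are norms $\|v\|_y=\max(\|v^s\|_y,\|v^u\|_y)$, within a factor $C$ of the Euclidean norm, in which $DS(y)$ contracts $E^s$ and expands $E^u$ by at least the factor $\lambda$. The function $\log J$ is Hölder continuous with uniform constants.*
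2. Shadowing: *If $(x_t)_{t\in\mathbb Z}$ lies in $U$ and $|x_{t+1}-Sx_t|\le a\le\delta_0$ for all $t$, then some $y\in\Lambda_S$ satisfies $|x_t-y_t|\le Ca$ for all $t$.*
3. Partition sums: *For each $\delta>0$ there is a constant $C_\delta$ such that, for all $f\in\mathcal F_S$, $0\le\theta\le1$, $l\ge1$ and every $(l,\delta)$-separated set $\mathcal E$,*
$$\sum_{y\in\mathcal E}\frac{e^{\theta f_l(y)}}{J_l(y)}\le C_\delta\,e^{C\theta^2l}.\tag{1}$$

PROOF. For parts 1 and 2 see [12], Chapters 6, 18 and 19, and [17]. By Bowen [3], the sum in (1) is at most a constant times the exponential of $l$ times the pressure of $\theta f-\log J$. This pressure vanishes at $\theta=0$, is analytic in the potential, and has derivative $\mu_S(f)=0$ there [4, 18].

For uniformity, conjugate $S|_{\Lambda_S}$ to one fixed map of $\mathcal U$ by structural stability. The conjugacies and their inverses are uniformly Hölder. Hence the potentials stay in a bounded subset of a fixed Hölder space. On that subset, Bowen's constant and the second derivative of the pressure are bounded. □

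From now on $\mathcal U$ is such a neighborhood. The letters $c,C$ denote positive constants that may change from line to line. They depend only on $\mathcal U$ and on the regularity parameters $\sigma,p$ of Definition 7.

PROPOSITION 5 (Nearby orbits). *There are $\delta>0$ and $\lambda_1>1$ with the following property. Let $S\in\mathcal U$ and $y\in\Lambda_S$. Suppose that $x_0,\dots,x_l$ satisfy $|x_t-y_t|\le\delta$ and $|x_{t+1}-Sx_t|\le h\le\delta$. Then*
$$|x_t-y_t|\le Ch+C\lambda_1^{-\min(t,l-t)}\max(|x_0-y_0|,|x_l-y_l|).\tag{2}$$

PROOF. Put $\Delta_t=x_t-y_t$, so that
$$\Delta_{t+1}=DS(y_t)\Delta_t+O(\delta|\Delta_t|+h).$$
Estimate the stable part of $\Delta_t$ from time $t-1$ and the unstable part from time $t+1$. For small $\delta$ this gives
$$\|\Delta_t\|\le\lambda_1^{-1}\max(\|\Delta_{t-1}\|,\|\Delta_{t+1}\|)+Ch,\qquad 0<t<l.$$
Evaluating at a maximum shows that $\max_t\|\Delta_t\|\le\max(\|\Delta_0\|,\|\Delta_l\|)+Ch$. Iterating the inequality $\min(t,l-t)$ times gives (2). □

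We fix this $\delta$ and record two consequences of the case $h=0$.

(C1) If $y,y'\in\Lambda_S$ stay $\delta$-close for $0\le t<l$, then $e^{\theta f_l}/J_l$ has the same value at $y$ and $y'$ up to a factor $C$, for $f\in\mathcal F_S$ and $0\le\theta\le1$. This follows by summing (2) and using Hölder continuity.

(C2) An $(l,a)$-separated set whose points stay pairwise $\delta$-close for $0\le t<l$ has at most $Ca^{-2d}$ elements. Indeed, by (2) the pairs $(y_0,y_{l-1})$ are $ca$-separated in $\mathbb T^{2d}$.

PROPOSITION 6 (Volume of a tube). *Let $S\in\mathcal U$, $y\in\Lambda_S$, and let $r,\xi>0$ be small. Let $F_t:B(y_t,r)\to\mathbb T^d$ be $C^1$ maps with $|DF_t-DS(y_t)|\le\xi$. Consider the points $x_0$ whose trajectory $x_{t+1}=F_t(x_t)$ satisfies $x_t\in B(y_t,r)$ for $0\le t\le l$. They form a set of volume at most*
$$Cr^de^{C\xi l}/J_l(y).$$

PROOF. Slice $B(y_0,r)$ by affine planes parallel to $E^u(y_0)$, and let $G$ be the part of the set in one slice. Since balls are convex, two trajectories starting in $G$ satisfy
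$$x_{t+1}-x'_{t+1}=(DS(y_t)+R_t)(x_t-x'_t),\qquad |R_t|\le\xi.$$
For small $\xi$, such linear maps preserve the cone $\|v^s\|\le\|v^u\|$ and do not decrease $\|v^u\|$ on it. Hence the map $\Psi(x_0)=(x_l-y_l)^u$ is injective on $G$.

The derivatives along a trajectory carry the plane $E^u(y_0)$ to graphs over $E^u(y_t)$ of slope at most one. In unstable coordinates, each step acts on such a graph as $DS(y_t)|_{E^u}+O(\xi)$. The Jacobian of $\Psi$ is therefore at least $e^{-C\xi l}J_l(y)$.

The image of $\Psi$ lies in a ball of radius $Cr$ in $E^u(y_l)$. The area formula bounds the volume of $G$, and integration over the slices gives the claim. □

**5. Convergence of the random operators.**

5.1. *Outline of the method.*

STEP 1 (*From matrices to operators*). Matrices built on different partitions have different index sets and cannot be averaged. We extend each of them to a Markov operator on bounded functions on $U$, and state assumptions on its mean and its range of dependence.

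STEP 2 (*Escape from tubes*). We show that the chain leaves a thin tube around any given orbit at an exponential rate. This holds for every regular realization of the discretization.

STEP 3 (*High powers*). We bound the expectation of $\exp(\theta\sum_{t<m}f(X_t))$ by a sum over orbits that shadow the chain $(X_t)$. While an orbit visits new places, the random operator can be replaced by its mean. When the orbit returns close to an earlier position, it has to repeat its past for some time. There are few ways to do so, and Step 2 makes each of them expensive.

5.2. *Step 1: From matrices to operators.* For a partition, let $\mathsf M(z,\cdot)$ be the uniform distribution on the cell containing $z$, and let $\varrho g$ be the vector of cell averages of $g$. For the sample matrix, let $\mathsf M(z,\cdot)$ be the uniform distribution on the sample points in $B(z,\varepsilon)$, and let $\varrho g=(g(Y_i))_i$. In both cases put
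$$\mathsf Pg(x)=\int g(x')\,\mathsf M(Tx,dx'),\qquad x\in U.\tag{3}$$
The definitions give $\varrho\mathsf P=P\varrho$, which is the relation used in [20]. The output of the algorithm is $\pi=w\varrho$, so
$$\pi\mathsf P=wP\varrho=\pi.$$
It therefore suffices to study the invariant probability measures of $\mathsf P$.

DEFINITION 7 (*Regular kernels*). Let $\sigma,p>0$. Let $\gamma>0$ be the small constant, depending only on $\mathcal U$ and $\sigma$, that is chosen in the proof of Proposition 9. A Markov kernel $\mathsf M$ on $\mathbb T^d$ is *regular at scale $\varepsilon$* if the following hold for every $z$.

(R1) $\mathsf M(z,\cdot)$ is carried by a closed convex set $V(z)$ with $z\in V(z)\subset B(z,\varepsilon)$, and $V(z)$ contains a ball of radius $\sigma\varepsilon$.

(R2) $\mathsf M(z,B)\ge p$ for every ball $B\subset V(z)$ of radius $\gamma\varepsilon$.

(R3) $p\,\varepsilon^d\,\mathsf M(z,\cdot)\le\int_{B(z,2\varepsilon)}\mathsf M(z',\cdot)\,dz'$.

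The kernel of an $(\varepsilon,\sigma)$-regular partition is regular when $p$ is small enough in terms of $\sigma$ and $\gamma$. For (R3), restrict the integral to the cell of $z$.

We write $\mathbb E$ for expectation over the random operator, and $\mathbf P_x$ for the law of the chain with a given kernel $\mathsf P$, started at $x$.

DEFINITION 8 (*Admissible random operators*). Let $S\in\mathcal U$ be deterministic and let $\kappa>0$. A random operator of the form (3), in which both $T$ and $\mathsf M$ may be random, is *admissible* with parameters $\varepsilon,a,\rho,\eta$ and event $\Omega_0$ if the following hold.

(A1) On $\Omega_0$, we have $T\in\mathcal U$ and $\sup|T-S|\le a$, and $\mathsf M$ is regular at scale $\varepsilon$.

(A2) If $A,A'\subset U$ are at distance greater than $\rho$, then $(\mathsf P(x,\cdot))_{x\in A}$ and $(\mathsf P(x,\cdot))_{x\in A'}$ are independent.

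(A3) There is a probability density $\nu\le p^{-1}a^{-d}$ such that $\mathbb E\,\mathsf P(x,dx')\le e^\eta\,\nu(x'-Sx)\,dx'$ for all $x\in U$.

(A4) $\varepsilon\le a\le\min(\rho^2,\varepsilon\rho^{-\kappa})$, $\ \eta\le\rho^{\kappa/3}$, and $\log(1/\varepsilon)\le\rho^{-\kappa}$.

The constant $\kappa=\kappa(\mathcal U,\sigma,p)$ is chosen in Section 5.4. Throughout this section, $\rho$ is assumed to be small in terms of $\mathcal U,\sigma,p$.

5.3. *Step 2: Escape from tubes.*

PROPOSITION 9 (Escape). *Let $T\in\mathcal U$ and let $\mathsf M$ be regular at a small scale $\varepsilon$. For every orbit $z_t=T^tz$ in $\Lambda_T$, all $\varepsilon\le r\le\delta$, and all $x$ and $N$,*
$$\mathbf P_x\big(|X_t-z_t|\le r\text{ for }0\le t\le N\big)\le C(r/\varepsilon)^Ce^{-cN}.$$

PROOF. The chain satisfies $|X_{t+1}-TX_t|\le\varepsilon$. Put $\Delta_t=X_t-z_t$ and $L=\lceil\log(r/\varepsilon)/\log\lambda_1\rceil$. By (2), the event implies
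$$|\Delta_t|\le R\varepsilon\qquad\text{for }L\le t\le N-L,$$
where $R$ depends only on $\mathcal U$. We show that from any position with $|\Delta_t|\le R\varepsilon$, this bound is violated within a bounded number of steps with probability bounded below.

The set $V(TX_t)$ contains a ball $B(u,\sigma\varepsilon)$. Let $e$ be a unit vector in $E^u(z_{t+1})$. At one of the two points $u\pm\sigma\varepsilon e/2$, the unstable coordinate relative to $z_{t+1}$ has norm at least $2c_1\varepsilon$, where $c_1=c_1(\mathcal U,\sigma)>0$. If $\gamma$ is small, (R2) gives $\|\Delta^u_{t+1}\|\ge c_1\varepsilon$ with probability at least $p$.

Now let $c_2\in(0,1)$. At a later time $j$, shrink $V(TX_j)$ toward the point $TX_j$ by the factor $c_2$. By convexity the result lies in $V(TX_j)$, and it contains a ball of radius $c_2\sigma\varepsilon$. If $\gamma\le c_2\sigma$, then $|X_{j+1}-TX_j|\le c_2\varepsilon$ with conditional probability at least $p$. In that case, as long as $|\Delta_j|\le R\varepsilon$ and $\|\Delta_j^u\|\ge c_1\varepsilon$,
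$$\|\Delta^u_{j+1}\|\ge\lambda\|\Delta^u_j\|-C(R^2\varepsilon^2+c_2\varepsilon)\ge\tfrac{1+\lambda}2\,\|\Delta_j^u\|,$$
provided that $c_2=c_2(\mathcal U,\sigma)$ and $\varepsilon$ are small. This fixes $c_2$, and then $\gamma$.

Thus there is a constant $j_0$ such that the bound $|\Delta|\le R\varepsilon$ is violated within $j_0$ steps with probability at least $p^{j_0}$. By the Markov property, the probability in the statement is at most $(1-p^{j_0})^{\lfloor(N-2L)/j_0\rfloor}$ when $N\ge2L$. This gives the claim. □

5.4. *Step 3: High powers.* Let $\mathsf P$ be admissible. Put $N=\lfloor c_0\log(1/\rho)\rfloor$, where $c_0=c_0(\mathcal U)>0$ is so small that, for $y,y'\in\Lambda_S$,
$$|y-y'|\le2\rho\quad\Longrightarrow\quad|y_i-y'_i|\le\rho^{1/2}\ \text{ for }0\le i\le N.\tag{4}$$
Set
$$m=\lfloor\rho^{-2\kappa}\rfloor,\qquad\theta=\rho^{\kappa/6},\qquad\beta=\rho^{5\kappa},\qquad r=C_1a,$$
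where $C_1=C_1(\mathcal U)$ is a large constant fixed in the next proof.

Let $\mathcal E$ be a maximal $(m,a)$-separated subset of $\Lambda_S$. For $y\in\mathcal E$, write $B_t=B(y_t,r)$ and define
$$\mathsf K_t(x,dx')=\mathbb 1_{B_t}(x)\,\mathsf P(x,dx')\,\mathbb 1_{B_{t+1}}(x'),\qquad q(y)=\int\mathsf K_0\cdots\mathsf K_{m-1}1(x)\,dx.$$
For $f\in\mathcal F_S$, put
$$Z(f)=\sum_{y\in\mathcal E}e^{\theta f_m(y)}q(y).$$
The set $\mathcal E$ is deterministic, so the randomness enters only through $q$.

PROPOSITION 10 (Reduction to tubes). *On $\Omega_0$, every invariant probability measure $\pi$ of $\mathsf P$ and every $f\in\mathcal F_S$ satisfy*
$$e^{m\theta\pi(f)}\le C\varepsilon^{-d}e^{mr}Z(f).$$

PROOF. Let $(X_t)_{t\in\mathbb Z}$ be the stationary chain with marginal $\pi$. It satisfies $|X_{t+1}-SX_t|\le2a$. By shadowing and the maximality of $\mathcal E$, there is a point $y\in\mathcal E$, depending on the path, with
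$$|X_t-y_t|\le C_2a\qquad\text{for }0\le t\le m.\tag{5}$$
Here $C_2$ depends only on $\mathcal U$.

Fix $y\in\mathcal E$ and $x\in B(y_0,C_2a)$. If $C_1\ge C_2$ is large enough, then $B(Tx,2\varepsilon)\subset T(B_0)$. Condition (R3) and the substitution $z'=Tx'$ give
$$\mathsf P(x,\cdot)\le C\varepsilon^{-d}\int_{B_0}\mathsf P(x',\cdot)\,dx'.$$
Hence the event (5) has probability at most $C\varepsilon^{-d}q(y)$. On this event, $\sum_{t<m}f(X_t)\le f_m(y)+mr$.

Summing over $y$ bounds the expectation of $\exp(\theta\sum_{t<m}f(X_t))$ by the right-hand side of the claim. By Jensen's inequality and stationarity, this expectation is at least $e^{m\theta\pi(f)}$. □

We now choose $\kappa$. On $\Omega_0$, an orbit of $S$ in $\Lambda_S$ is an $a$-pseudo-orbit of $T$. It therefore lies within $Ca$ of an orbit of $T$ in $\Lambda_T$. Proposition 9 and (A4) give
$$\mathsf K_t\cdots\mathsf K_{t+N-1}1\le C(a/\varepsilon)^Ce^{-cN}\le C\rho^{cc_0-C\kappa}.$$
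Fix $\kappa<1/4$ so small that the last exponent is at least $6\kappa$. Then, for small $\rho$,
$$\mathsf K_t\cdots\mathsf K_{t+N-1}1\le\beta\qquad\text{on }\Omega_0.\tag{6}$$

Next we decompose the time interval $\{0,\dots,m-1\}$, in a way that depends only on $y$. Call $t$ a *return* if $|y_t-y_{t'}|\le2\rho$ for some $0\le t'<t$.

Scan the times from left to right. When a return $t$ is met, declare $\{t,\dots,t+N-1\}$ a *block*, record the smallest such $t'$ as its *pointer*, and resume the scan at $t+N$. The last block is cut off at $m-1$ if necessary. The maximal intervals outside the blocks are called *runs*. No time in a run is a return.

PROPOSITION 11 (Mean weight of a tube). *Suppose that $y\in\mathcal E$ has $j$ blocks, and that its runs start at times $t_i$ and have lengths $l_i$. Then*
$$\mathbb E\,[\mathbb 1_{\Omega_0}q(y)]\le\beta^{j-1}\prod_i\frac{Ce^{C\theta^2l_i}}{J_{l_i}(y_{t_i})}.$$

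PROOF. For a block of full length starting at $t$, let $\mathsf K=\mathsf K_t\cdots\mathsf K_{t+N-1}$. In the definition of $q(y)$, replace $\mathsf K(x,\cdot)$ by
$$\mathsf K(x,\cdot)\,\mathbb 1\{\mathsf K1(x)\le\beta\}.$$
By (6), this changes nothing on $\Omega_0$. The new kernel has mass at most $\beta$ for every realization, and it depends only on the restriction of $\mathsf P$ to $B_t\cup\dots\cup B_{t+N-1}$. We may now drop the indicator of $\Omega_0$.

We remove the factors from right to left. A full block at the right end is bounded by $\beta$, and a shortened block by 1.

Suppose that the right end is a run $\{t,\dots,t+l-1\}$. For each time $i$ in it, $B_i$ is at distance greater than $2\rho-2r>\rho$ from $B_0\cup\dots\cup B_{i-1}$. By (A2), $\mathsf K_i$ is independent of all factors to its left. We can therefore replace $\mathsf K_{t+l-1},\dots,\mathsf K_t$ by their means, one after the other.

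By (A3), the resulting deterministic function of $x$ is at most $e^{\eta l}$ times the probability that the chain
$$\widetilde X_t=x,\qquad\widetilde X_{i+1}=S\widetilde X_i+\zeta_i$$
stays in the balls $B_i$ up to time $t+l$. Here the $\zeta_i$ are independent with density $\nu$.

Condition on $\zeta_{t+1},\zeta_{t+2},\dots$. The density of $\widetilde X_{t+1}$ is at most $Ca^{-d}$. Apply Proposition 6 from time $t+1$ on, with $F_i=S+\zeta_i$ and $\xi=Cr$. The probability is at most
$$Ca^{-d}r^d\,\frac{e^{Crl}}{J_{l-1}(y_{t+1})}\le\frac{Ce^{Cal}}{J_l(y_t)}.$$
This bound does not depend on $x$, and $\eta+a\le2\theta^2$ by (A4). We continue in the same way with the remaining factors. At least $j-1$ blocks have full length, and the final integration over $B_0$ contributes a factor at most one. □

PROPOSITION 12 (Mean of the sum over tubes). *For every $f\in\mathcal F_S$,*
$$\mathbb E\,[\mathbb 1_{\Omega_0}Z(f)]\le\varepsilon^{-C}e^{Cm\theta^2}.$$

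PROOF. For each $l$, fix a maximal $(l,\delta/4)$-separated set $\mathcal E_l$. Assign to $y\in\mathcal E$ a *code*, consisting of:

- the starting times of its blocks and their pointers;
- for each run, with start $t$ and length $l$, a point of $\mathcal E_l$ whose orbit is $\delta/4$-close to $y_t,\dots,y_{t+l-1}$.

We first bound the number of points with a given code. Let $y,y'$ have the same code and put $D_t=|y_t-y'_t|$. In a run, $D_t\le\delta/2$. In a block with start $t$ and pointer $t'<t$, (4) gives
$$D_{t+i}\le D_{t'+i}+2\rho^{1/2}.$$
By induction, $D_t\le\delta/2+2t\rho^{1/2}$ for all $t<m$. Since $\kappa<1/4$, this is at most $\delta$. By (C2), at most $Ca^{-2d}$ points of $\mathcal E$ share a code.

Next we sum over codes. Each block contributes at most $e^{C\theta N}\le C$ to $e^{\theta f_m(y)}$. In each run, (C1) allows us to replace $y$ by the recorded point of $\mathcal E_l$, at the cost of a factor $C$. Summing over that point by (1) gives at most $Ce^{C\theta^2l}$.

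With $j$ blocks there are at most $j+1$ runs, and at most $m^{2j}$ choices of starting times and pointers. Proposition 11 therefore yields
$$\mathbb E\,[\mathbb 1_{\Omega_0}Z(f)]\le Ca^{-2d}\beta^{-1}e^{Cm\theta^2}\sum_{j\ge0}(Cm^2\beta)^j.$$
Since $m^2\beta\le\rho^\kappa$, the series is at most 2. Finally, $a\ge\varepsilon$ and $\beta\ge\rho^2\ge\varepsilon$. □

5.5. *The convergence theorem.*

THEOREM 13 (Convergence of admissible operators). *Let $\mathsf P$ be admissible and let $\rho$ be small. Then, on $\Omega_0$ and outside an event of probability at most $\exp(-\rho^{-\kappa}/2)$, every invariant probability measure $\pi$ of $\mathsf P$ satisfies*
$$W(\pi,\mu_S)\le C\rho^{\kappa/(6d)}.$$
*The constants are uniform in $S\in\mathcal U$.*

PROOF. Fix $f\in\mathcal F_S$. By Proposition 12 and Markov's inequality, outside an event of probability $\exp(-\rho^{-\kappa})$,
$$\mathbb 1_{\Omega_0}Z(f)\le\varepsilon^{-C}\exp(Cm\theta^2+\rho^{-\kappa}).$$
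Each of $\log(1/\varepsilon)$, $\rho^{-\kappa}$ and $mr$ is at most $Cm\theta^2$. Proposition 10 then gives $\pi(f)\le C\theta$, simultaneously for all invariant $\pi$.

As in [20], covering numbers make the bound uniform in $f$. For $h>0$, the class $\mathcal F_S$ has an $h$-net in the supremum norm with at most $\exp(Ch^{-d})$ elements. This is the classical entropy bound for Lipschitz functions. Take $h=\rho^{\kappa/(6d)}$. A union bound over the net leaves an exceptional probability of at most
$$\exp(C\rho^{-\kappa/6}-\rho^{-\kappa})\le\exp(-\rho^{-\kappa}/2).$$
Outside the exceptional event, $W(\pi,\mu_S)\le C\theta+h$. □

**6. Discretizations built from a sample.** The following theorem makes Results 2 and 3 precise.

THEOREM 14 (Convergence for every map). *Let $T\in\mathcal A^2$. There are $D_0,c>0$ with the following property. Let $Y_1,Y_2,\dots$ be independent and uniform on $\mathbb T^d$, let $D\ge D_0$, and put $\varepsilon_n=(D\log n/n)^{1/d}$. Then almost surely, for all large $n$, every output $\pi_n$ of Ulam's method on the sample partition satisfies*
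$$W(\pi_n,\mu_T)\le n^{-c}.$$
*The same holds for the sample matrix.*

PROOF. First replace the sample by a Poisson process of intensity $n$, ordered by independent uniform labels. We verify Definition 8 with
$$S=T,\qquad a=\varepsilon=\varepsilon_n,\qquad\rho=\varepsilon^{1/2},\qquad\eta=0.$$
Condition (A4) holds for large $n$.

*The sample matrix.* If $B(z,\varepsilon)$ contains no sample point, define $\mathsf M(z,\cdot)$ to be uniform on that ball. Then $\mathbb E\,\mathsf M(z,\cdot)$ is uniform on $B(z,\varepsilon)$, which gives (A3). The measure $\mathsf M(z,\cdot)$ depends only on the points in $B(z,\varepsilon)$. Since $T$ is bi-Lipschitz, (A2) follows.

Take $\sigma=1$ and $V(z)=B(z,\varepsilon)$. Let $\Omega_0$ be the event that every ball of radius $\gamma\varepsilon$ contains at least $c'\gamma^dn\varepsilon^d$ points, and every ball of radius $\varepsilon$ at most $C'n\varepsilon^d$ points. Here $c',C'$ are suitable constants depending only on $d$. Chernoff's bound and a union bound over a net of centers give $\Pr(\Omega_0^c)\le n^{-3}$ when $D_0$ is large.

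On $\Omega_0$, conditions (R1) and (R2) are immediate. For (R3), consider an atom $Y_j$ of $\mathsf M(z,\cdot)$. It receives comparable mass from $\mathsf M(z',\cdot)$ for every $z'\in B(Y_j,\varepsilon)$, and this ball lies in $B(z,2\varepsilon)$.

*The sample partition.* We localize the construction by the usual argument for sequential packing (Penrose [16]). Call a sequence of sample points a *chain* if its labels decrease and consecutive points are within $\varepsilon/4$. Put $k=\lceil\log^2n\rceil$. The expected number of chains with $k$ points is at most
$$n\,(CD\log n)^{k-1}/k!,$$
which decays faster than any power of $n$.

Let $\Omega_0$ be the event that there is no such chain and that every ball of radius $\varepsilon/4$ contains a sample point. For large $D_0$ and $n$, we have $\Pr(\Omega_0^c)\le n^{-3}$. On $\Omega_0$, every point of the torus is within $\varepsilon/2$ of a kept point, and kept points are more than $\varepsilon/4$ apart. The partition is thus $(\varepsilon,1/8)$-regular.

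Whether a point is kept is determined by the chains that start at it. On $\Omega_0$, the cell containing $z$ is determined by the kept points in $B(z,2\varepsilon)$, and hence by the sample in $B(z,k\varepsilon)$.

We therefore redefine $\mathsf M(z,\cdot)$ by running the construction on the points of $B(z,k\varepsilon)$ alone, with ties broken by the labels. If this does not produce a cell of diameter at most $\varepsilon$ containing a ball of radius $\varepsilon/8$, we use the uniform distribution on $B(z,\varepsilon)$. This does not change $\mathsf M$ on $\Omega_0$, so (A1) holds.

The new kernel satisfies (A2), because $k\varepsilon=o(\rho)$. Its law is translation invariant and its density is at most $C\varepsilon^{-d}$. Hence $\mathbb E\,\mathsf M(z,dx')=\nu(x'-z)\,dx'$ with $\nu\le C\varepsilon^{-d}$, which is (A3).

*Return to a fixed sample size.* In both cases, Theorem 13 gives the claimed bound with failure probability at most $2n^{-3}$. The Poisson process has exactly $n$ points with probability at least $c/\sqrt n$. Conditionally on this event it is an independent uniform sample. The failure probability for the original sample is therefore $O(n^{-5/2})$, and the Borel–Cantelli lemma completes the proof. □

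**7. Fixed partitions.** We now keep the partitions deterministic and take the randomness from the map. For each mesh size we average over a single component of a random perturbation. Its amplitude is slightly larger than the mesh, and its correlation length is much larger still.

7.1. *Dependence of the SRB measure on the map.* Continuity of the SRB measure is well known. We include a proof of the quantitative form that we need.

PROPOSITION 15. *If $S,T\in\mathcal U$ and $\|S-T\|_{C^1}\le\rho$ with $\rho$ small, then $W(\mu_T,\mu_S)\le C\rho^{1/2}$.*

PROOF. Choose $z\in\Lambda_T$ and let $B=B(z,\rho)$. For $x\in B$, join the backward $T$-orbit of $z$ to the forward $T$-orbit of $x$. This is a $C\rho$-pseudo-orbit of $S$ in $U$.

Let $\mathcal E\subset\Lambda_S$ be a maximal $(l,\rho)$-separated set. By shadowing, $B$ is covered by the sets
$$\{x:|T^tx-y_t|\le C\rho\text{ for }0\le t\le l\},\qquad y\in\mathcal E.$$
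Bound their volumes by Proposition 6 with $F_t=T$. Then group the points of $\mathcal E$ according to nearby points of a maximal $(l,\delta/4)$-separated set, and use (C1), (C2) and (1). For $f\in\mathcal F_S$ and $0<\theta\le1$, we obtain
$$\frac1{|B|}\int_B\exp\Big(\theta\sum_{t<l}f(T^tx)\Big)dx\le C\rho^{-2d}e^{Cl(\theta^2+\rho)}.$$
Apply Jensen's inequality, divide by $l$ and let $l\to\infty$. Time averages converge to $\mu_T(f)$ almost everywhere on $B$, so $\theta\mu_T(f)\le C(\theta^2+\rho)$. Take $\theta=\rho^{1/2}$. □

7.2. *A random perturbation.* Fix $s\in\{2,3,\dots,\infty\}$. For $i\ge1$, put
$$L_i=\lceil2^{i/(s+1)}\rceil\quad\text{if }s<\infty,\qquad L_i=\lceil2^{\sqrt i}\rceil\quad\text{if }s=\infty.$$
Choose $\psi\in C_c^\infty((-1,1)^d)$ with $\sum_{j\in\mathbb Z^d}\psi(x-j)^2=1$. Let $g_{i,j}$, for $j\in(\mathbb Z/L_i\mathbb Z)^d$, be independent standard Gaussian vectors in $\mathbb R^d$. Define on $\mathbb T^d$
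$$G_i(x)=\sum_{j\in\mathbb Z^d}\psi(L_ix-j)\,g_{i,\,j\bmod L_i},\qquad v_i=2\Phi(G_i)-1,\qquad v=\sum_{i\ge1}2^{-i}v_i,$$
where the normal distribution function $\Phi$ acts on each coordinate. These fields have three properties.

- Each $G_i(x)$ is standard Gaussian, so $v_i(x)$ is uniform on $[-1,1]^d$.
- The restrictions of $v_i$ to sets farther apart than $\rho_i=2\sqrt d/L_i$ are independent.
- Almost surely $\max_j|g_{i,j}|\le i$ for all large $i$. For those $i$,
$$\|v_i\|_{C^k}\le C_k(iL_i)^k\qquad\text{for every }k.\tag{7}$$

In particular, the series for $v$ converges in $C^s$ almost surely.

7.3. *Convergence for almost every map.* The following theorem makes Result 1 precise.

THEOREM 16 (Convergence on fixed partitions). *Fix $(\varepsilon_n,\sigma)$-regular partitions with $\varepsilon_n=O(n^{-\alpha})$ for some $\alpha>0$. Let $T_*:\overline U\to\mathbb T^d$ be any $C^s$ map, let $\tau>0$, and put $T=T_*+\tau v$. Almost surely on the event $\{T\in\mathcal A^s\}$, there is $c>0$ such that, for all large $n$, every output $\pi_n$ of Ulam's method for $T$ satisfies*
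$$W(\pi_n,\mu_T)\le\begin{cases}\varepsilon_n^{\,c},&s<\infty,\\[2pt]\exp\big(-c\sqrt{\log(1/\varepsilon_n)}\big),&s=\infty.\end{cases}$$

Thus every translate of the set of exceptional maps is null for the law of $v$. After restricting this law to a compact set of positive measure, this is the definition of a shy set in [10]. Note also that if $T_*\in\mathcal A^s$, the event $\{T\in\mathcal A^s\}$ has probability tending to one as $\tau\to0$.

PROOF. Countably many neighborhoods as in Proposition 4 cover $\mathcal A^2$. It suffices to fix one of them, $\mathcal U$, and to argue on the event $\{T\in\mathcal U\}$. Let $\kappa$ be the corresponding constant.

Given a large $n$, write $\varepsilon=\varepsilon_n$. Let $i=i(n)$ be the largest integer with $\tau2^{-i}\rho_i^{\kappa/2}\ge\varepsilon$, and put
$$b=\tau2^{-i},\qquad\rho=\rho_i,\qquad a=\sqrt d\,(b+\varepsilon),\qquad S=T-bv_i.$$
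The ratios $\rho_i/\rho_{i+1}$ are bounded, so
$$\rho^{-\kappa/2}\le b/\varepsilon\le C\rho^{-\kappa/2}.\tag{8}$$
Moreover, $i\asymp\log(1/\varepsilon)$ and $b=O(\rho^3)$.

Condition on all fields $v_{i'}$ with $i'\ne i$. Then $S$ is deterministic. Suppose that $S\in\mathcal U$, and let $\Omega_0=\{T\in\mathcal U\}$. We check Definition 8.

Condition (A1) holds because the partition is regular and $|T-S|\le\sqrt d\,b$. Condition (A2) holds because $\mathsf P(x,\cdot)$ is a function of $v_i(x)$.

For (A3), note that $Tx$ is uniform on the cube $Q=Sx+[-b,b]^d$. On a cell $V$, the density of $\mathbb E\,\mathsf P(x,\cdot)$ is therefore
$$\frac{|V\cap Q|}{|V|\,|Q|}\le(2b)^{-d}.$$
This density vanishes outside $Sx+[-b-\varepsilon,b+\varepsilon]^d$. So (A3) holds with $\nu$ uniform on $[-b-\varepsilon,b+\varepsilon]^d$ and $\eta=d\log(1+\varepsilon/b)$.

By (8), $\eta\le d\rho^{\kappa/2}$ and $a/\varepsilon\le C\rho^{-\kappa/2}$. Also $a=O(\rho^3)$. For both choices of $L_i$,
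$$\rho^{-\kappa}/\log(1/\varepsilon)\to\infty.\tag{9}$$
Hence (A4) holds for large $n$.

Apply Theorem 13 and integrate over the conditioning. The probability that $S,T\in\mathcal U$ and some output has $W(\pi_n,\mu_S)>C\rho^{\kappa/(6d)}$ is at most $\exp(-\rho^{-\kappa}/2)$. By (9) and $\varepsilon_n=O(n^{-\alpha})$, these probabilities are summable in $n$.

By (7), almost surely $\|T-S\|_{C^2}\to0$ and $\|T-S\|_{C^1}\le\rho$ for large $n$. Since $\mathcal U$ is open, $T\in\mathcal U$ implies $S\in\mathcal U$ for large $n$. The Borel–Cantelli lemma and Proposition 15 now give
$$W(\pi_n,\mu_T)\le C\rho^{\kappa/(6d)}+C\rho^{1/2}$$
for all large $n$. Finally, $\log(1/\rho)\asymp\log(1/\varepsilon)$ if $s<\infty$, and $\log(1/\rho)\asymp\sqrt{\log(1/\varepsilon)}$ if $s=\infty$. □

**8. Conclusion.** For mixing hyperbolic attractors in flat space, Ulam's method converges without Markov partitions and without smoothing. On ordinary grids it finds the SRB measure of almost every map. For a particular map, convergence can be guaranteed almost surely by drawing the partition from a random sample.

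Two questions remain. We do not know whether exceptional maps exist for the cubic grids. Our theorems also concern only the stationary vector, and make no claim about the other eigenvalues of the Ulam matrix.
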